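\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\mA}{\mathcal A}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mH}{\mathcal H}
\newcommand{\mO}{\mathcal O}
\newcommand{\mT}{\mathcal T}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Fpb}{\overline{\mathbb F}_p}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CT}{CT}
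\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\title{Langlands reciprocity with coefficients in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
Let $F$ be a global function field of characteristic $p$. We prove that the Hecke eigenvalues of automorphic forms with coefficients in characteristic $p$, for any split reductive group over $F$, any level and any weight, are given by algebraic Hecke characters. The same holds for Drinfeld modular forms of arbitrary rank. Mod $p$ eigensystems correspond bijectively to multiplicative maps from the Galois group of $F$ to the monoid of mod $p$ Satake parameters.
\end{abstract}
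\tableofcontents

This note proves a reciprocity law for automorphic forms over a global function field $F$ when the coefficient field has the same characteristic $p$ as $F$. For an eigenform on a split reductive group $G$ and a dominant coweight $\mu$, the eigenvalue of the Hecke operator $T_{x,\mu}$ either vanishes at every unramified place $x$, or is given at almost every place by an algebraic Hecke character. See Theorem \ref{T: main} for the precise statement, and Theorem \ref{T: bijection} for the resulting mod $p$ Langlands correspondence.

The question has two sources. The first is Zhu's integral Satake isomorphism \cite{Zh}. It expresses the mod $p$ Satake isomorphism of Herzig \cite{He1} through the dual group: a mod $p$ Satake parameter is a point of the quotient $\bS$ of the asymptotic cone of $\hat G$ by conjugation. This is a local statement, and one would like to know what ties together the parameters of one automorphic form at different places. For $\ell$-adic cusp forms with $\ell\ne p$, the answer is V.~Lafforgue's Galois representation \cite{La}. In characteristic $p$ we find that it is a multiplicative map from $\Gal_F$ to $\bS$, which is itself a commutative monoid. This agrees with the fact, recorded in \cite{Zh}, that the monoid in Cass's mod $p$ geometric Satake equivalence \cite{Ca} is solvable.

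The second source is the theory of Drinfeld modular forms. In rank two, B\"ockle attached one-dimensional Galois representations to cuspidal eigenforms, using the cohomology of crystals on Drinfeld modular curves \cite{Bo1}, and then showed that they come from Hecke characters \cite{Bo2}. Modular forms and Hecke operators in higher rank are developed in \cite{BBP}. As far as we know, in rank at least three the eigenvalues had been determined only for particular forms, such as Eisenstein series. Theorem \ref{T: Drinfeld} extends B\"ockle's theorem to every rank and to all the Hecke operators.

The proof uses no moduli space and no cohomology. An ordinary eigenform defines a periodic measure on a unipotent group, and Hecke operators act on it through dilations by elements $a\in F^\times$. In characteristic $p$ every locally constant periodic function is a polynomial over $\bF_p$. So the moments of the measure are polynomial in $a$, and a multiplicative polynomial function is a product of ring homomorphisms. The converse direction rests on the finite generation of the module of automorphic functions over the \emph{integral} Hecke algebra at one place (Proposition \ref{P: finite}).

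\section{The reciprocity law}
Let $F$ be a global function field with constant field $\bF_q$ of characteristic $p$ and with ad\`ele ring $\bA$. For a place $x$ we use the usual notations $F_x,\mO_x,\varpi_x,\ord_x$, and $\bA^Z$ denotes the ad\`eles away from a set $Z$ of places. Let $C$ be an algebraically closed field of characteristic $p$. All representations are on $C$-vector spaces.

Let $G$ be a split connected reductive group over $\bF_p$, with Borel subgroup $B=TN$, root homomorphisms $u_\al$ and longest Weyl element $w_0$. Let $X$ be the coweight lattice of $T$, and $X^+$ the monoid of dominant coweights. Parabolic subgroups $P=MU$ are always standard, and $P=G$ is allowed.

\subsection{Satake parameters in characteristic $p$}\label{SS: Satake}
Let $E=F_x$, $\mO=\mO_x$, $\varpi=\varpi_x$ and $K=G(\mO)$. The algebra $H_G=C_c(K\backslash G(E)/K,\bZ)$ acts on $K$-fixed vectors by $\Phi v=\sum_{g\in G(E)/K}\Phi(g)gv$. For $\mu\in X^+$ let $T_\mu$ be the characteristic function of the union of the $K\la(\varpi)K$ with $\la\in X^+$ and $\la\le\mu$. We need the following form of the mod $p$ Satake isomorphism. The transform
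\[
 \CT:H_G\otimes\bF_p\to\bF_p[X],\qquad \CT(\Phi)=\sum_{\la\in X}\ \sum_{u\in N(E)/N(\mO)}\Phi(\la(\varpi)u)\,e^\la
\]
is an injective ring homomorphism, and
\begin{equation}\label{E: Satake}
 \CT(T_\mu)=e^{w_0\mu}.
\end{equation}
See \cite{He1} and \cite[\S 5]{He2}. Formula \eqref{E: Satake} is also the reduction of the integral isomorphism in \cite[\S 2]{Zh}: since Kazhdan--Lusztig polynomials have constant term $1$, the trace function of the intersection complex of a Schubert variety reduces, up to the sign of the shift, to $T_\mu$.

Thus $T_\mu T_{\mu'}=T_{\mu+\mu'}$ mod $p$, and $\Spec(H_G\otimes \bF_p)$ is the toric monoid
\[
 \bS=\Spec\bF_p[X^+].
\]
By \cite[\S 1.4]{Zh} this is the quotient of the asymptotic cone mentioned above. The \emph{Satake parameter} of an eigenvector $v$ is the point $s\in\bS(C)$, that is, the monoid homomorphism $s:X^+\to(C,\times)$, with $T_\mu v=s(\mu)v$. The set where $s$ does not vanish is a face of $X^+$: it consists of the dominant coweights that are central in some standard Levi subgroup.

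\subsection{Automorphic forms and Hecke characters}
A \emph{weight} of $G$ is a finite dimensional representation $V$ of $G(F)$ obtained by pulling back an algebraic representation of $G(C)^n$ along field embeddings $\tau_1,\dots,\tau_n:F\to C$. We allow $n=0$. Weights of $P$ are defined in the same way. Let $\mA(V)$ be the space of functions $f:G(\bA)\to V$ that are right invariant under an open subgroup and satisfy
\[
 f(\ga g)=\ga f(g),\qquad \ga\in G(F).
\]
We impose no growth condition. The group $G(\bA)$ acts by right translation. An \emph{eigenform outside $S$}, for $S$ a finite set of places, is a non-zero $f$ that is a $G(\mO_x)$-fixed Hecke eigenvector for every $x\notin S$. We write $T_{x,\mu}f=s_x(\mu)f$.

An \emph{algebraic Hecke character} is a homomorphism $\chi:\bA^\times\to C^\times$ with open kernel whose restriction to $F^\times$ is a finite product $\prod_j\tau_j^{n_j}$, with $\tau_j:F\to C$ embeddings and $n_j\in\bZ$ (compare \cite{Gr,Bo2}).

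\begin{lem}\label{L: unique}
An algebraic Hecke character is determined by its values $\chi(\varpi_x)$ at almost all $x$.
\end{lem}
\begin{proof}
Suppose that $\chi$ is trivial on $F_x^\times$ outside a non-empty finite set $S$, and let $\mO_S\subset F$ be the semilocal ring of $S$. Then $\prod\tau_j^{n_j}$ is trivial on $1+\mathfrak a$ for some non-zero ideal $\mathfrak a$ in the radical of $\mO_S$. Let $\tau=(\tau_j):F\to C^n$, and let $Y$ be the Zariski closure of $\tau(\mathfrak a)$. For $0\neq a\in \mO_S$, multiplication by $\tau(a)$ is an automorphism of $C^n$ that maps $Y$ into itself, hence onto itself. So $Y\supset\tau(F)$. The identity $\prod(1+y_j)^{n_j}=1$, with denominators cleared, holds on $Y$. Therefore $\chi$ is trivial on $F^\times$, and $\chi=1$ by weak approximation.
\end{proof}

\begin{thm}\label{T: main}
Let $f\in\mA(V)$ be an eigenform outside $S$, and let $\mu\in X^+$. Suppose that $s_x(\mu)\neq0$ for one place $x\notin S$. Then $s_x(\mu)\neq 0$ for all but finitely many $x$. Moreover, there is a unique algebraic Hecke character $\chi_\mu$ that is unramified and satisfies
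\[
 s_x(\mu)=\chi_\mu(\varpi_x)
\]
at every $x\notin S$ with $s_x(\mu)\neq0$.
\end{thm}

So the coweights $\mu$ to which the theorem applies form a face of $X^+$, and on this face $\chi_{\mu+\mu'}=\chi_\mu\chi_{\mu'}$. In particular, almost all the parameters $s_x$ lie in a single torus orbit of $\bS$.

When $C=\Fpb$ there is no embedding $F\to C$, and algebraic Hecke characters are the characters of finite order of $\bA^\times/F^\times$. In this case we obtain a complete correspondence. Call a map $\varrho:\Gal_F\to\bS(\Fpb)$ a \emph{parameter} if it is locally constant and $\varrho(gg')=\varrho(g)\varrho(g')$. We do not require $\varrho(1)=1$. Identify two systems $(s_x)$ if they agree at almost all places.

\begin{thm}\label{T: bijection}
The rule $s_x=\varrho(\Frob_x)$ is a bijection between parameters and the systems of Hecke eigenvalues of eigenforms $G(F)\backslash G(\bA)\to\Fpb$.
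\end{thm}

\begin{ex}
Let $G=\mathrm{PGL}_2$, let $\mu$ be the minuscule coweight, and let $f$ be the reduction of the primitive integral newform of a non-isotrivial elliptic curve over $F$. Then $s_x(\mu)$ is the trace of Frobenius mod $p$, and $\chi_\mu$ describes the \'etale quotient of the $p$-torsion. The exceptional places in Theorem \ref{T: main} are those of supersingular reduction. So they cannot be removed from the statement.
\end{ex}

\subsection{Drinfeld modular forms}\label{SS: Drinfeld}
Fix a place $\infty$, and let $C=\bC_\infty$ be the completed algebraic closure of $F_\infty$. Let $\widetilde\Omega^r$ be the cone over Drinfeld's period domain, that is, the analytic space of column vectors $z=(z_1,\dots,z_r)$ with $F_\infty$-linearly independent entries. A \emph{weak modular form} of rank $r$, weight $k$ and type $l$ is a function $f(z,g)$ on $\widetilde\Omega^r\times\GL_r(\bA^\infty)$ that is holomorphic and homogeneous of degree $-k$ in $z$, is right invariant under an open subgroup in $g$, and satisfies
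\[
 f(\ga z,\ga g)=\det(\ga)^{-l}f(z,g),\qquad\ga\in\GL_r(F).
\]
Drinfeld modular forms are the weak modular forms that are holomorphic at the boundary \cite{BBP}. We will not need this condition. For $x\ne\infty$ let $T_{x,i}$ be the operator attached to the coweight $(1^i,0^{r-i})$. These coweights are minuscule, so the $T_{x,i}$ are the usual double coset operators.

\begin{thm}\label{T: Drinfeld}
Let $f\ne0$ be a weak modular form of rank $r$ that is an eigenvector of $T_{x,1},\dots,T_{x,r}$ for almost all $x$. There are unique algebraic Hecke characters $\chi_1,\dots,\chi_r$ such that
\[
 T_{x,i}f=\chi_i(\varpi_x)f\quad\text{for almost all }x.
\]
They are trivial on $F_\infty^\times$.
\end{thm}

\begin{cor}\label{C: Galois}
Suppose in addition that the eigenvalues are algebraic over $F$. There is a finite extension $L/F$ and, for almost every place $w$ of $L$, there are continuous characters $\varrho_{i,w}:\Gal_F\to L_w^\times$ such that $\varrho_{i,w}(\Frob_x)$ is the eigenvalue of $T_{x,i}$ for almost all $x$.
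\end{cor}

\begin{rmk}
(1) For a mod $p$ eigensystem that lifts to a cusp form in characteristic zero, one should also be able to extract $\chi_\mu$ from the unit root part of an $F$-isocrystal, by combining \cite{La} with Abe's crystalline companions \cite{Ab}. Non-trivial weights have no such lift.

(2) We treat only split groups, we do not bound the exceptional set of places, and we prove a converse only in the setting of Theorem \ref{T: bijection}.
\end{rmk}

\section{Moments of ordinary vectors}
In this section we prove Theorems \ref{T: main} and \ref{T: Drinfeld}. Both will follow from Proposition \ref{P: key}.

\subsection{Ordinary parts}\label{SS: ordinary}
We use the local notation of \S\ref{SS: Satake}. The following constructions are variants of Emerton's ordinary part \cite{Em}. For a smooth representation $\pi$ of $P(E)$ put
\[
 J_P(\pi)=\varinjlim\pi^{U_0}.
\]
Here $U_0$ runs over the compact open subgroups of $U(E)$, and for $U_0\subset U_1$ the transition map is $\tr_{U_0}^{U_1}v=\sum_{u\in U_1/U_0}uv$. This is a smooth representation of $M(E)$. Let $v_P$ be the class of $v\in\pi^{U(\mO)}$. If $\mu\in X^+$ is positive on the roots of $U$ and $\zeta=\mu(\varpi)$, let
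\[
 h_\zeta v=\sum_{u\in U(\mO)/\zeta U(\mO)\zeta^{-1}}u\zeta v .
\]
The groups $\zeta^{-n}U(\mO)\zeta^n$ exhaust $U(E)$. So $J_P(\pi)=\pi^{U(\mO)}[h_\zeta^{-1}]$, with $\zeta$ acting as $h_\zeta$.

Let $\hat J_P(\pi)$ be the space of finitely additive maps $A\mapsto\tilde v(A)\in\pi$, defined on the compact open subsets of $U(E)$, such that $\tilde v(uA)=u\tilde v(A)$. The group $M(E)$ acts by $(m\tilde v)(A)=m\tilde v(m^{-1}Am)$. Taking the class of $\tilde v(U_0)$, for any $U_0$, gives an equivariant map $\hat J_P(\pi)\to J_P(\pi)$.

For each $P$ we fix a coweight $\nu=\nu_P$ that is central in $M$ and positive on the roots of $U$.

\begin{lem}\label{L: lift}
Let $\zeta=\nu(\varpi)$ and $c\in C^\times$. Then $\hat J_P(\pi)^{\zeta=c}\to J_P(\pi)^{\zeta=c}$ is an isomorphism.
\end{lem}
\begin{proof}
The right side is the space of $v\in\pi^{U(\mO)}$ with $h_\zeta v=cv$. The unique eigenvector $\tilde v$ with $\tilde v(U(\mO))=v$ is given by $\tilde v(u\zeta^nU(\mO)\zeta^{-n})=c^{-n}u\zeta^nv$.
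\end{proof}

\begin{lem}\label{L: Hecke}
Let $v$ be a $K$-fixed vector in a smooth representation of $G(E)$.
\begin{enumerate}
\item For $\mu\in X^+$ we have $(T_\mu v)_P=T^M_\mu v_P$, where $T_\mu^M$ is the corresponding element of $H_M$.
\item If $Q\subset P$ and $v_Q=0$, then $(v_P)_{Q\cap M}=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $\Phi\in H_G$ define $S_P\Phi\in H_M$ by $S_P\Phi(m)=\sum_{u\in U(\mO)\backslash U(E)}\Phi(um)$. By the Iwasawa decomposition, $\Phi v$ is the sum over $m\in M(E)/M(\mO)$ of the $U(\mO)$-fixed vectors
\[
 v_m=\sum_{u\in U(E)/U_m}\Phi(um)\,umv,\qquad U_m=mU(\mO)m^{-1}.
\]
For $U_1$ large, exchanging the two sums gives $\tr_{U(\mO)}^{U_1}v_m=S_P\Phi(m)\tr_{U_m}^{U_1}(mv)$. Hence $(\Phi v)_P=(S_P\Phi)v_P$. Applying \eqref{E: Satake} to $T_{-w_0\mu}(g)=T_\mu(g^{-1})$ gives $S_BT_\mu=e^\mu$ mod $p$, and the same holds for $M$. As $S_B=S_{B\cap M}\circ S_P$ and $S_{B\cap M}$ is injective mod $p$, we get $S_PT_\mu=T_\mu^M$ mod $p$.

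(2) The unipotent radical of $Q$ is $U\rtimes U'$ with $U'\subset M$. The trace of $v$ to a large subgroup $U_1\rtimes U_1'$ vanishes. This trace equals $\sum_{u\in U_1'/U'(\mO)}u\tr_{U(\mO)}^{U_1}v$, whose class in $J_P$ is $\tr_{U'(\mO)}^{U'_1}v_P$.
\end{proof}

The trivial representation shows that $s(\mu)\neq0$ need not imply $v_P\ne0$ for any proper $P$. The next lemma says that this is the only obstruction. (For irreducible admissible representations, compare \cite[Theorem 1.1]{AHV}.) Let $G_\mu(E)$ be the normal subgroup of $G(E)$ generated by the root subgroups of those simple factors of $G$ on which $\mu$ is not central. We use the same notation for Levi subgroups and over $F$.

\begin{lem}\label{L: degenerate}
Let $v$ be a $K$-fixed eigenvector with parameter $s$, and let $\mu\in X^+$.
\begin{enumerate}
\item If $s(\mu)\neq0$ and $v_P=0$ for all $P\ne G$, then $G_\mu(E)$ fixes $v$.
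\item If $G_\mu(E)$ fixes $v$, then $\mu(\varpi)v=s(\mu)v$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take a simple factor on which $\mu$ is not central. Let $G'$ be the group generated by its root subgroups, and $X'$ its coroot lattice. A multiple of $\mu$ is the sum of a non-zero $\la_0\in X'\cap X^+$ and another dominant coweight, so $s(\la_0)\ne0$. The set $Y=G'K/K$ is the union of the $K\la(\varpi)K/K$ with $\la\in X'\cap X^+$, and it is exhausted by the supports of the $T_{j\la_0}$.

Let $K'$ be a compact open subgroup of $G'K$. We claim that $\sum_{y\in O}yv=0$ for all but finitely many $K'$-orbits $O\subset Y$. We may assume that $K'$ is a principal congruence subgroup. It is normal in $K$, so it suffices to treat the orbit of $\la(\varpi)K$ for $\la\in X^+$ with $\langle\al,\la\rangle$ large for some simple root $\al$. Let $P=MU$ be the maximal parabolic omitting $\al$, and let $U'=K'\cap U(E)$. By the Iwahori decomposition, $K'\cap N(E)$ is transitive on this orbit, and it normalizes $U'$. So the sum over the orbit is a sum of translates of
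\[
 \la(\varpi)\tr_{U(\mO)}^{\la(\varpi)^{-1}U'\la(\varpi)}v .
\]
This vanishes for $\langle\al,\la\rangle$ large because $v_P=0$. The claim follows.

Let $v'$ be the sum of all the orbit sums. It does not depend on $K'$, so it is fixed by $G'$. Taking $K'=K$ gives $v'=T_{j\la_0}v=s(\la_0)^jv$ for $j$ large.

(2) The support of $T_\mu$ lies in $\mu(\varpi)G_\mu(E)K$. The number of cosets in it is the sum of the coefficients of $\CT(T_\mu)$, which is $1$ mod $p$.
\end{proof}

\subsection{Polynomial maps}
A map $\psi$ between $\bF_p$-vector spaces is \emph{polynomial of degree $\le d$} if $\psi(b)=\sum_{j=0}^dL_j(b,\dots,b)$, where $L_j$ is additive in each of its $j$ variables. No continuity is required. Composites and bilinear products of polynomial maps are polynomial, with the usual bounds on the degree. The $(d+1)$-fold differences of $\psi$ vanish. Every map defined on a finite $\bF_p$-vector space is polynomial.

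The next lemma resembles the description of multiplicative polynomial laws by symmetric powers. Here only a function is given, so we supply a proof.

\begin{lem}\label{L: multiplicative}
Let $\fn$ be a proper ideal of a commutative $\bF_p$-algebra $R$. Let $\psi:1+\fn\to (C,\times)$ be a monoid homomorphism. Suppose that for some $d$, every relation $\sum_ic_ia_i^{\otimes d}=0$ in $R^{\otimes d}$, with $c_i\in\bF_p$ and $a_i\in1+\fn$, implies $\sum_ic_i\psi(a_i)=0$. Then $\psi$ is a product of at most $d$ ring homomorphisms $R\to C$. Their values are algebraic over the field generated by the values of $\psi$.
\end{lem}
\begin{proof}
Let $R_1=\bF_p\oplus\fn$, and let $R_0\subset R_1^{\otimes d}$ be the span of the $a^{\otimes d}$ with $a\in1+\fn$. It is a subring, and $\psi$ defines a ring homomorphism $R_0\to C$.

We show by the valuative criterion that $R_1^{\otimes d}$ is integral over $R_0$. Let $\sigma_1,\dots,\sigma_d$ be homomorphisms from $R_1$ to a valued field such that $\prod_i|\sigma_i(a)|\le1$ for all $a\in1+\fn$. Let $b\in\fn$. Choose a non-constant $g\in\bF_p[t]$ with $g(0)=1$ that does not vanish at the reduction of any integral $\sigma_i(b)$. Then $|g(\sigma_i(b))|$ equals $1$ if $\sigma_i(b)$ is integral and exceeds $1$ otherwise. Since $g(b)\in1+\fn$, every $\sigma_i(b)$ is integral.

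So $R_0\to C$ extends to $R_1^{\otimes d}$, which means that $\psi=\prod\sigma_i$ with $\sigma_i:R_1\to C$. If $\sigma_i$ kills $\fn$, it can be omitted. If $\sigma_i(b)\neq0$ for some $b\in\fn$, it extends to $R$ by $a\mapsto\sigma_i(ab)/\sigma_i(b)$. The last assertion follows from integrality.
\end{proof}

Note that a polynomial map of degree $\le d$ on $R$, restricted to $1+\fn$, is a linear function of $a^{\otimes d}\in R_1^{\otimes d}$. Indeed, one makes it homogeneous by means of the projection $R_1\to\bF_p$.

\subsection{Moments}\label{SS: moments}
Fix $P=MU$, a coweight $\mu\in X^+$ that is positive on the roots of $U$, and a weight $W$ of $P$. Put
\[
 \Gamma=U(F)\,M_\mu(F)\,\mu(F^\times)\subset P(F).
\]
Let $Z$ be a non-empty finite set of places, $F_Z=\prod_{x\in Z}F_x$, and $R\subset F$ the ring of functions regular outside $Z$. An element $\ga=u_0m\in P(F)$ acts on $U(F_Z)$ by $\ga\cdot u=u_0mum^{-1}$, and on functions $\phi:U(F_Z)\to W$ by $(\ga\phi)(u)=\ga\,\phi(\ga^{-1}\cdot u)$. Let
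\[
 \mT_Z=C_c^\infty(U(F_Z),W).
\]
Fix a non-zero proper ideal $\fn\subset R$, and let $\Lambda=\ker(U(R)\to U(R/\fn))$. We call a function $\phi:U(F_Z)\to W$ \emph{periodic} if it is locally constant and fixed by $\Lambda$.

\begin{lem}\label{L: polynomial}
The group $\Lambda$ has a compact open fundamental domain in $U(F_Z)$. For every periodic $\phi$ there are an integer $d$ and a product $\kappa$ of embeddings $F\to C$ such that the maps
\[
 a\mapsto\kappa(a)\bigl(\mu(a)^{-1}\phi\bigr)(u),\qquad b\mapsto\bigl((m u_\al(b))^{-1}\phi\bigr)(u)
\]
are given by polynomial maps $F\to W$ of degree $\le d$, for all $u\in U(F_Z)$, all $m\in M(F)$ and all roots $\al$ of $M$.
\end{lem}
\begin{proof}
Order the roots $\al_1,\dots,\al_n$ of $U$ by increasing height, and identify $U(F_Z)$ with $F_Z^n$ through $\prod_iu_{\al_i}$. Left multiplication by $u_{\al_i}(b)$ adds $b$ to the $i$th coordinate and does not change the earlier ones. Since $\fn$ is a discrete cocompact $\bF_p$-subspace of $F_Z$, we can write $F_Z=\fn\oplus D$ with $D$ a compact open \emph{subgroup}. This is where the characteristic of $F$ matters.

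Put $u^{(0)}=u$. Let $b_i$ be the $\fn$-component of the $i$th coordinate of $u^{(i-1)}$, and let $u^{(i)}=u_{\al_i}(-b_i)u^{(i-1)}$. Then $u=u_{\al_1}(b_1)\cdots u_{\al_n}(b_n)u^{(n)}$ is the unique decomposition of $u$ in $\Lambda\cdot D^n$. So $D^n$ is a fundamental domain. The projections to $\fn$ and $D$ are additive, so $b_i$ and $u^{(n)}$ are polynomial maps of $u$.

The restriction of $\phi$ to $D^n$ factors through a finite quotient of this $\bF_p$-vector space, so it is polynomial. The matrix of $u_{\al_i}(b)$ on $W$ has entries that are ordinary polynomials in the $\tau_j(b)$. Therefore
\[
 \phi(u)=u_{\al_1}(b_1)\cdots u_{\al_n}(b_n)\,\phi(u^{(n)})
\]
is a polynomial map $F_Z^n\to W$.

For $m\in M(F)$ we have $(m^{-1}\phi)(u)=m^{-1}\phi(mum^{-1})$. In the two cases of the lemma, the coordinates of the conjugate of $u$ are ordinary polynomials in $a$ or $b$, with coefficients in $F_Z$ and of bounded degree. It remains to choose $\kappa=\prod_j\tau_j^e$ with $e$ so large that the matrix $\kappa(a)\mu(a)^{-1}$ on $W$ is polynomial in $a$.
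\end{proof}

Now let $\pi$ be any representation of $\Gamma$, and let $\beta:\pi\otimes\mT_Z\to C$ be a $\Gamma$-invariant linear form. For $v\in\pi^\Lambda$ and $\phi$ periodic, define the \emph{moment}
\[
 I(v,\phi)=\beta(v,1_\mF\,\phi),
\]
where $\mF$ is a compact open fundamental domain. It does not depend on $\mF$. For $\phi_0\in\mT_Z$ we have
\begin{equation}\label{E: unfold}
 \beta(v,\phi_0)=I\Bigl(v,\sum\nolimits_{u\in\Lambda}u\phi_0\Bigr).
\end{equation}
Suppose that $m\in\Gamma\cap M(F)$ satisfies $m\Lambda m^{-1}\subset\Lambda$, and put $h_mv=\sum_{u\in\Lambda/m\Lambda m^{-1}}umv$. The disjoint union of the sets $(um)^{-1}\cdot\mF$ is again a fundamental domain for $\Lambda$. So the invariance of $\beta$ gives
\begin{equation}\label{E: moment}
 I(h_mv,\phi)=I(v,m^{-1}\phi).
\end{equation}

\subsection{From moments to Hecke characters}
We keep $P,\mu,W$ and $\Gamma$. Fix a place $\infty$, and a character $\theta$ of $\Gamma$, trivial on $U(F)M_\mu(F)$, such that $\theta\circ\mu$ extends to a smooth character $\chi_\infty$ of $F_\infty^\times$. Given a representation of $P(\bA^\infty)$, we let $\ga\in\Gamma$ act on it by $\theta(\ga)$ times the image of $\ga$ in $P(\bA^\infty)$.

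\begin{prop}\label{P: key}
Let $\pi$ be a smooth representation of $G(\bA^\infty)$, generated by a vector $f$ that is a Hecke eigenvector with parameter $s_x$ for almost all $x$. Suppose that there is a non-zero $\Gamma$-invariant linear form $\beta:\pi\otimes\mT_{\{\infty\}}\to C$. Then there is an algebraic Hecke character $\chi$, with component $\chi_\infty$ at $\infty$, such that $s_x(\mu)=\chi(\varpi_x)$ for almost all $x$.
\end{prop}

Let $\bar\pi$ be the quotient of $\pi$ by the largest $P(\bA^\infty)$-subrepresentation on which $\beta$ vanishes. The first step, which is empty when $\mu$ is central in $M$, transports the triviality of $\theta$ on $M_\mu$ from $\infty$ to the other places.

\begin{lem}\label{L: propagate}
Let $x\ne\infty$, $\zeta=\nu(\varpi_x)$ and $c\in C^\times$. Then $M_\mu(F_x)$ acts trivially on $J_P(\bar\pi)^{\zeta=c}$, where $J_P$ is taken at $x$.
\end{lem}
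\begin{proof}
Put $Z=\{\infty,x\}$. By Lemma \ref{L: lift} the space in question is $\Pi=\hat J_P(\bar\pi)^{\zeta=c}$, a smooth representation of $M(F_x)\times P(\bA^Z)$. Let $\Gamma$ act through its image in this group, twisted by $\theta$. Then $(\ga\tilde v)(\ga\cdot A)=\ga(\tilde v(A))$ in $\bar\pi$. Hence the formula
\[
 \tilde\beta(\tilde v,\phi\otimes1_A)=\beta(\tilde v(A),\phi),\qquad \phi\in\mT_{\{\infty\}},\ A\subset U(F_x),
\]
defines a $\Gamma$-invariant form on $\Pi\otimes\mT_Z$.

Fix a root $\al$ of $M_\mu$, and let $\SL_2(F_x)$ act on $\Pi$ through the corresponding homomorphism. Fix $\tilde v\in\Pi$ and $\phi_0\in\mT_Z$. Let $\Pi_0$ be the span of $\SL_2(F_x)\tilde v$, and $\ell=\tilde\beta(\,\cdot\,,\phi_0)$. Choose $\fn$ such that $\tilde v$ is fixed by the congruence subgroup of level $\fn$ in $P(\bA^Z)$. The group $\Delta\subset \Gamma$ generated by $u_{\pm\al}(\fn)$ normalizes $\Lambda$, and it acts on $\Pi_0$ through its component at $x$. By \eqref{E: unfold}, \eqref{E: moment} and Lemma \ref{L: polynomial}, there is a $d$ such that
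\[
 \ell\Bigl(m\prod_{i=0}^d\bigl(u_\al(b_i)-1\bigr)v'\Bigr)=0\qquad(m\in\Delta,\ b_i\in\fn,\ v'\in\Pi_0).
\]
Since $\infty\in Z$, the ideal $\fn$ is dense in $F_x$. By smoothness, the identity holds for all $m\in\SL_2(F_x)$ and $b_i\in F_x$.

Let $\Pi_1$ be the quotient of $\Pi_0$ by the largest $\SL_2(F_x)$-subrepresentation killed by $\ell$. We have shown that the augmentation ideal of $u_\al(F_x)$ acts nilpotently on $\Pi_1$. In a smooth representation of $\SL_2(F_x)$, a vector fixed by $u_\al(F_x)$ is fixed by the whole group. So $\Pi_1$ has a finite filtration with trivial graded pieces, and it is trivial because $\SL_2(F_x)$ is perfect. In particular $\ell(g\tilde v)=\ell(\tilde v)$ for $g\in \SL_2(F_x)$.

Thus $\tilde\beta$ vanishes on the span $\Pi'$ of the $(g-1)\Pi$ with $g\in M_\mu(F_x)$. This span is stable under $M(F_x)\times P(\bA^Z)$. So the vectors $\tilde v(A)$ with $\tilde v\in\Pi'$ span a $P(\bA^\infty)$-subrepresentation of $\bar\pi$ on which $\beta$ vanishes. It follows that $\Pi'=0$.
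\end{proof}

\begin{proof}[Proof of Proposition \ref{P: key}]
Take $Z=\{\infty\}$. After replacing $f$ by a translate, which affects only finitely many places, we may assume that $\beta(f,\,\cdot\,)\neq0$. Choose a non-zero proper ideal $\fn\subset R$ such that $f$ is fixed by the congruence subgroup of level $\fn$ and is an eigenvector at every $x\nmid\fn\infty$. By \eqref{E: unfold} there is a periodic $\phi$ with $I(f,\phi)\ne0$. Let $\bar f$ be the image of $f$ in $\bar\pi$. For $x\nmid\fn\infty$ put $h_x=h_{\mu(\varpi_x)}$.

We first show that
\begin{equation}\label{E: relation}
 h_x^{n}\bigl(h_x-s_x(\mu)\bigr)\bar f=0\quad\text{for some $n$ depending on $x$.}
\end{equation}
This says that $\mu(\varpi_x)\bar f_P=s_x(\mu)\bar f_P$ at $x$, so we may assume $\bar f_P\ne0$. By Lemma \ref{L: Hecke}, $\nu(\varpi_x)$ acts on $\bar f_P$ by the scalar $s_x(\nu)$, which is therefore non-zero. Every $M$-dominant coweight becomes dominant after adding a multiple of $\nu$. So $\bar f_P$ is an eigenvector of $H_M$, and $T^M_\mu$ acts on it by $s_x(\mu)$. Now apply Lemma \ref{L: propagate}, and then Lemma \ref{L: degenerate}(2) for $M$.

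Let $\mH$ be the polynomial ring over $C$ in the commuting operators $h_x$. The elements $h$ with $I(h\mH\bar f,\phi)=0$ form a proper ideal of $\mH$. Choose a maximal ideal containing it. By \eqref{E: relation}, this is the kernel of a homomorphism $\mH\to C$, $h_x\mapsto c_x$, with
\[
 c_x\in\{0,s_x(\mu)\}.
\]
For $a\in1+\fn$, strong approximation for $U$ shows that the operator $h_{\mu(a)}$ of \S\ref{SS: moments} acts on $\mH\bar f$ as $\chi_\infty(a)\prod_xh_x^{\ord_x(a)}$. Take $d$ and $\kappa$ from Lemma \ref{L: polynomial}, and define a monoid homomorphism on $1+\fn$ by
\[
 \psi(a)=\kappa(a)\chi_\infty(a)\prod_{x\nmid\fn\infty}c_x^{\ord_x(a)}\qquad(0^0=1).
\]
Suppose that $\sum e_ia_i^{\otimes d}=0$ with $e_i\in\bF_p$. Then $\sum e_i\kappa(a_i)\mu(a_i)^{-1}\phi=0$ by Lemma \ref{L: polynomial}. By \eqref{E: moment}, the element $\sum e_i\kappa(a_i)\chi_\infty(a_i)\prod_xh_x^{\ord_x(a_i)}$ lies in our ideal. Hence $\sum e_i\psi(a_i)=0$, and Lemma \ref{L: multiplicative} gives $\psi=\prod\sigma_j$ for ring homomorphisms $\sigma_j:R\to C$.

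Let $\fn'$ be the product of $\fn$ and the non-zero kernels of the $\sigma_j$. The injective $\sigma_j$ extend to $F$. Let $\omega$ be their product divided by $\kappa$. For $a\in1+\fn'$ we obtain
\begin{equation}\label{E: reciprocity}
 \chi_\infty(a)\prod_{x\nmid\fn'\infty}c_x^{\ord_x(a)}=\omega(a)\neq 0.
\end{equation}
Every $x\nmid\fn'\infty$ is a zero of some $a\in1+\fn'$. So $c_x\ne0$, and therefore $c_x=s_x(\mu)$.

Let $\bA^\times_{\fn'}$ be the group of id\`eles congruent to $1$ modulo $\fn'$ at the places dividing $\fn'$. The left side of \eqref{E: reciprocity} defines a character of $\bA^\times_{\fn'}$ with open kernel. It agrees with $\omega$ on $F^\times\cap\bA^\times_{\fn'}$, since this group is generated by $1+\fn'$. As $\bA^\times=F^\times\bA^\times_{\fn'}$, the two characters glue to the required $\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main}]
Let $\infty\notin S$ be any place with $s_\infty(\mu)\neq0$. By Lemma \ref{L: unique} it suffices to find an algebraic Hecke character that is unramified and has the required value at $\infty$ and at almost all other places. Let $\mu_0$ lie in the relative interior of the face where $s_\infty$ does not vanish. The cases of $\mu_0$ and $\mu+\mu_0$ imply that of $\mu$ by division. So we may assume that $\mu$ lies in this relative interior.

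We apply \S\ref{SS: ordinary} at $\infty$. Choose $P$ minimal with $f_P\ne0$. As in the previous proof, $c=s_\infty(\nu)$ is non-zero and $f_P$ is an eigenvector of $H_M$. So $\nu$ lies in the face, and consequently $\mu$ is positive on the roots of $U$. By minimality and Lemma \ref{L: Hecke}(2), Lemma \ref{L: degenerate} applies to $M$ and $f_P$. Thus $M_\mu(F_\infty)\mu(F_\infty^\times)$ acts on $f_P$ by a character $\theta$ that is trivial on $M_\mu(F_\infty)$, and
\[
 \theta(\mu(a))=s_\infty(\mu)^{\ord_\infty(a)}.
\]
Lift $f_P$ to $\tilde f\in\hat J_P(\mA(V))^{\zeta=c}$ by Lemma \ref{L: lift}. This vector has the same Hecke eigenvalues as $f$ away from $\infty$. Let $\pi$ be the representation of $G(\bA^\infty)$ that it generates, let $W=V^*$, and put
\[
 \beta(\tilde v,1_A\otimes w)=\langle w,\tilde v(A)(1)\rangle .
\]
For $\ga\in\Gamma$, the function $(\ga\tilde v)(\ga\cdot A)$ is the right translate of $\tilde v(A)$ by $\ga\in G(\bA)$. Its value at $1$ is $\ga\,\tilde v(A)(1)$, so $\beta$ is invariant. It is non-zero because $G(F)G(\bA^\infty)$ is dense in $G(\bA)$. Proposition \ref{P: key} gives the character.
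\end{proof}

\begin{rmk}
The last paragraph also applies at a place $\infty$ where $f$ generates the Steinberg representation. The big cell gives a non-zero $T(F_\infty)$-fixed element of $\hat J_B$. So $\chi_\mu$ exists for every $\mu\in X^+$ and is trivial on $F_\infty^\times$. This is the case of harmonic cocycles on the building with values in $V$.
\end{rmk}

\subsection{Residues}
We use the notation of \S\ref{SS: Drinfeld}, and write $\mO(r)$ for the ring of holomorphic functions on $\widetilde\Omega^r$. The form $\beta$ will come from iterated residues. The idea of passing from functions on $\widetilde\Omega^r$ to distributions on the boundary is that of \cite{Te} and \cite{ST}. In rank two, the resulting moments are related to the coefficients of the expansion at a cusp, whose behaviour under Hecke operators was studied by Armana \cite{Ar}.

Let $r\ge2$ and write $z=(z_1,z')$. A point $z'$ of the Berkovich space $\widetilde\Omega^{r-1}$ defines a norm $b\mapsto|bz'|$ on row vectors $b\in F_\infty^{r-1}$. This norm depends continuously on $z'$, and its non-zero values form a discrete subset of $\mathbb R_{>0}$. Let $\ve\in|C^\times|$ be different from all these values. Near $z'$, the lattice $L_\ve=\{b:|bz'|<\ve\}$ is constant, and the circles $|z_1-bz'|=\ve$ lie in $\widetilde\Omega^r$. For $\xi\in\mO(r)$ and $\phi\in C_c^\infty(F_\infty^{r-1})$, take $\ve$ so small that $\phi$ is $L_\ve$-invariant, and put
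\[
 \Res(\xi,\phi)(z')=\sum_{b\in F_\infty^{r-1}/L_\ve}\phi(b)\res_{|z_1-bz'|=\ve}(\xi\,dz_1).
\]
Each residue is a Laurent coefficient, so it is holomorphic near $z'$. By the residue theorem the sum does not depend on $\ve$. Hence $\Res(\xi,\phi)\in\mO(r-1)$. A matrix $\left(\begin{smallmatrix}a&b_0\\0&g\end{smallmatrix}\right)$ moves the hyperplane $z_1=bz'$ by $b\mapsto(ab+b_0)g^{-1}$, and it multiplies the relative differential $dz_1$ by $a$. So $\Res$ is equivariant for this parabolic subgroup, up to an algebraic character.

We say that $\xi$ is \emph{entire in $z_i$} if it extends to an entire function of $z_i$ whenever the other coordinates are fixed in $\widetilde\Omega^{r-1}(C)$. For $i=1$ this means that the Laurent expansions of $\xi$ on the circles above have no negative powers. Equivalently, $\Res(z_1^n\xi,\phi)=0$ for all $n\ge0$ and all $\phi$.

\begin{lem}\label{L: entire}
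Let $r\ge2$. A homogeneous $\xi\in\mO(r)$ that is entire in every variable is a polynomial.
\end{lem}
\begin{proof}
Let $e$ be the degree. For $r=2$, both $\xi(t,1)$ and $t^e\xi(t^{-1},1)$ are entire, and the claim is clear.

Let $r\ge3$ and write $\xi=\sum_{n\geq0}\xi_n(z')z_1^n$. Each $\xi_n$ is a Laurent coefficient, so it is holomorphic, and it is homogeneous of degree $e-n$. We check that it is entire in $z_2$. Fix $z''=(z_3,\dots,z_r)$ and $b\in F_\infty^{r-2}$, and a radius $\ve_2$ that is not a value of the norm attached to $z''$. Choose $\ve_1$ that is not such a value either, with $\ve_1/\ve_2\notin|F_\infty^\times|$. Then the product of the circles $|z_1|=\ve_1$ and $|z_2-bz''|=\ve_2$ lies in $\widetilde\Omega^r$. On it, the Laurent expansion of $\xi$ has no negative power of $z_2-bz''$, so neither has that of $\xi_n$. The same applies to $z_3,\dots,z_r$. By induction $\xi_n$ is a polynomial, and so it vanishes for $n>e$.
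\end{proof}

\begin{proof}[Proof of Theorem \ref{T: Drinfeld}]
For $0\le j<r$, let $P_j=M_jU_j$ be the upper triangular parabolic with Levi subgroup $\GL_1^j\times\GL_{r-j}$. It acts on the set of $j$-tuples of hyperplanes
\[
 z_i=b_i\,(z_{i+1},\dots,z_r),\qquad b_i\in F_\infty^{r-i},\quad 1\le i\le j .
\]
The group $U_j(F_\infty)$ acts simply transitively, and $M_j$ fixes the tuple with all $b_i=0$. Taking residues successively in $z_1,\dots,z_j$ therefore gives a map
\[
 \Res_j:\mO(r)\otimes C_c^\infty(U_j(F_\infty))\to\mO(r-j).
\]
It is $P_j(F)$-equivariant up to an algebraic character, it preserves homogeneity, and it is linear over $C[z_{j+1},\dots,z_r]$.

Let $\pi$ be the span of the right translates of $f$. The map $\pi\to\mO(r)$, $v\mapsto v(\,\cdot\,,1)$, is non-zero and is $\GL_r(F)$-equivariant up to a power of the determinant. Let $\mE_j$ be the image of
\begin{equation}\label{E: residue}
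 \pi\otimes C_c^\infty(U_j(F_\infty))\otimes C[z]\to\mO(r-j),\qquad v\otimes\phi\otimes\eta\mapsto\Res_j(\eta\, v(\,\cdot\,,1),\phi).
\end{equation}
It is spanned by homogeneous functions and is stable under $\GL_{r-j}(F)$. Take the largest $j<r$ with $\mE_j\ne0$. If $j=r-1$, then $\mE_j$ consists of Laurent polynomials in $z_r$. If $j<r-1$, its elements are entire in $z_{j+1}$, hence in every variable, so they are polynomials by Lemma \ref{L: entire}.

In both cases \eqref{E: residue} takes values in a direct sum of finite dimensional algebraic representations of $P_j$, and $C[z]$ is such a sum too. A non-zero component of \eqref{E: residue} is thus a $P_j(F)$-invariant form on $\pi\otimes C_c^\infty(U_j(F_\infty),W)$ for some weight $W$ of $P_j$. Proposition \ref{P: key}, with $\theta=1$, applies to every regular dominant $\mu$. Each coweight $(1^i,0^{r-i})$ is a difference of two of these. Uniqueness is Lemma \ref{L: unique}.
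\end{proof}

\begin{proof}[Proof of Corollary \ref{C: Galois}]
In the preceding proof, $\kappa$ is a power of the inclusion $F\subset C$. So $\psi$ has values algebraic over $F$, and by Lemma \ref{L: multiplicative} so do the embeddings in $\chi_i|_{F^\times}=\prod\tau_j^{n_j}$. As $\bA^\times/F^\times F_\infty^\times$ is compact, the $\chi_i$ and $\tau_j$ take values in a finite extension $L$. A place $w$ of $L$ induces a place $x_j$ of $F$ through $\tau_j$, and for almost all $w$ no $x_j$ is $\infty$. Then $y\mapsto\chi_i(y)\prod_j\tau_j(y_{x_j})^{-n_j}$ is a continuous character $\bA^\times/F^\times F_\infty^\times\to L_w^\times$. Apply class field theory.
\end{proof}

\section{The converse}
Eisenstein series realize the parameters with values in the open orbit of $\bS$. To reach the other orbits we degenerate them, and for this we need a finiteness theorem.

\subsection{Finite generation over the integral Hecke algebra}\label{SS: finite}
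Fix a place $x$, and an open subgroup $\mathcal K=\mathcal K^xG(\mO_x)$ of $\mathcal K_0=\prod_yG(\mO_y)$. We use the notations $K,\varpi,H_G$ of \S\ref{SS: Satake} at $x$. Let $\mathcal M$ be the free abelian group on $G(F)\backslash G(\bA)/\mathcal K$, with the action
\[
 [g]\Phi=\sum_{j\in G(F_x)/K}\Phi(j)[gj],\qquad\Phi\in H_G .
\]
The dual action is the usual one on automorphic functions. With $\mathbb Q_\ell$-coefficients, the next statement is a case of a theorem of Xue \cite{Xu}. What matters here is that $p$ is not inverted.

\begin{prop}\label{P: finite}
The $H_G$-module $\mathcal M$ is finitely generated.
\end{prop}
\begin{proof}
Define $\deg:T(\bA)\to X$ by $\deg\la(\varpi_y)=\deg(y)\la$. Let $2\rho$ be the sum of the positive roots. For $g=utk\in N(\bA)T(\bA)\mathcal K_0$ put $\delta(g)=-\langle2\rho,\deg t\rangle$. If $\mathbf e$ spans the top exterior power of $\operatorname{Lie}N$ in the exterior algebra of $\operatorname{Lie}G$, then $q^{-\delta(g)}$ is the ad\`elic norm $\|g^{-1}\mathbf e\|$. There are finitely many rational points of bounded height in a projective space. So for given $g$ and $n$, only finitely many $\ga\in B(F)\backslash G(F)$ satisfy $\delta(\ga g)\ge n$. Put $\hgt(g)=\max_\ga\delta(\ga g)$.

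Write $a_\la=\la(\varpi)^{-1}$. By reduction theory \cite{Ha}, there is a compact set $\Sigma=\Sigma\mathcal K_0$ with $G(\bA)=\bigcup_{\la\in X^+}G(F)a_\la\Sigma$. If $\ga^{-1}\in B(F)wB(F)$, then $\ga^{-1}\mathbf e$ has a non-zero component of weight $2w\rho$. The product formula now gives a constant $c_0$ such that, for $g\in a_\la\Sigma$,
\[
 \delta(\ga g)\le\deg(x)\langle2w\rho,\la\rangle+c_0,\qquad \delta(g)\ge\deg(x)\langle2\rho,\la\rangle-c_0 .
\]
In particular, the integer-valued function $\hgt$ is bounded below. Let $P$ be the maximal parabolic omitting a simple root $\al$. If $\ga\notin P(F)$, then $2\rho-2w\rho$ is a sum of simple roots in which $\al$ occurs. Hence
\begin{equation}\label{E: cusp}
 \delta(\ga g)\le\delta(g)-\langle\al,\la\rangle+2c_0\qquad(\ga\notin P(F)).
\end{equation}

We claim that if $g\in a_\la\Sigma$ and $\langle\al,\la\rangle$ is large enough, then $[g]$ lies in the submodule generated by the classes of smaller height. We may assume $g_x\in B(F_x)$. Let $\zeta=\nu_P(\varpi)$, and let $\Phi$ be the characteristic function of $K\zeta^{-1}K$. Then
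\[
 [g]=[g\zeta]\Phi-\sum_{j}[g\zeta j],
\]
where $j$ runs over the cosets in $K\zeta^{-1}K/K$ other than $\zeta^{-1}K$. It suffices to show that $\delta(\ga g\zeta j)<\hgt(g)$ for all $\ga\in G(F)$, both for these $j$ and for $j=1$.

For $\ga\notin P(F)$ this follows from \eqref{E: cusp}, since $\zeta j$ stays in a fixed compact set. For $\ga\in P(F)$ write $\ga g_x=bk$ with $b\in B(F_x)$ and $k\in M(\mO_x)$. As $k$ commutes with $\zeta$,
\[
 \delta(\ga g\zeta j)-\delta(\ga g)=\deg(x)\langle2\rho,\la'-\nu_P\rangle,\qquad\text{where }kj\in N(F_x)\la'(\varpi)^{-1}K .
\]
For $j=1$ we have $\la'=0$, and this is negative. For the other $j$ we use \cite[4.4.4]{BT}: the intersection $K\zeta^{-1}K\cap N(F_x)\la'(\varpi)^{-1}K$ is empty unless $\la'\le\nu_P$, and it equals $\zeta^{-1}K$ when $\la'=\nu_P$. Since $kj\notin\zeta^{-1}K$, we get $\la'<\nu_P$. This proves the claim.

By induction on the height, $\mathcal M$ is generated by the classes of the $g\in a_\la\Sigma$ for which all the $\langle\al,\la\rangle$ are bounded. These classes form finitely many orbits under the central elements $\la(\varpi)$, which act through $H_G$.
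\end{proof}

\subsection{Degeneration of Eisenstein series}
\begin{proof}[Proof of Theorem \ref{T: bijection}]
Let $C=\Fpb$. If $\varrho$ is a parameter, then $\epsilon=\varrho(1)$ is an idempotent of $\bS(C)$, so it is the characteristic function of a face of $X^+$. This face generates a direct summand $X_\epsilon$ of $X$, and $\varrho$ is a continuous homomorphism to $\operatorname{Hom}(X_\epsilon,C^\times)$. By Theorem \ref{T: main} and class field theory, every eigensystem comes from a parameter, which is unique by the Chebotarev density theorem.

Conversely, let $\varrho$ be a parameter. Since $X_\epsilon$ is a direct summand, class field theory gives a smooth character $\chi$ of $T(F)\backslash T(\bA)$ with
\[
 \varrho(\Frob_x)(\mu)=\epsilon(\mu)\chi(\mu(\varpi_x))
\]
for $x$ outside a finite set $S$. Put $\eta(t)=\chi(t)e^{\deg t}\in C[X]$. Choose $\mathcal K\subset\mathcal K_0$, maximal outside $S$ and small enough at $S$, so that
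\[
 \varphi(utk)=\eta(w_0tw_0^{-1})\qquad(u\in N(\bA),\ t\in T(\bA),\ k\in\mathcal K)
\]
is well defined. Extend $\varphi$ by zero outside $B(\bA)\mathcal K$. By \eqref{E: Satake}, we have $T_{x,\mu}\varphi=\eta(\mu(\varpi_x))\varphi$ for $x\notin S$.

Each value $\varphi(g)$ is a multiple of a monomial $e^\la$ with $\langle2\rho,\la\rangle=\delta(g)$. So the series
\[
 \operatorname{Eis}(g)=\sum_{\ga\in B(F)\backslash G(F)}\varphi(\ga g)
\]
converges in the ring of formal sums $\sum c_\la e^\la$ that have, for every $n$, finitely many terms with $\langle2\rho,\la\rangle\ge n$. This ring is a domain containing $C[X]$. The function $\operatorname{Eis}$ is non-zero: by \eqref{E: cusp}, at $g=a_\la$ with $\la$ sufficiently regular, the term $\ga=1$ is the only one of highest degree.

Let $\mathbb T=\bigotimes_{x\notin S}(H_{G(F_x)}\otimes C)$. Map it to $C[X^+]$ by $T_{x,\mu}\mapsto\chi(\mu(\varpi_x))e^{\deg(x)\mu}$, and put
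\[
 \mathcal M'=(\mathcal M\otimes C)\otimes_{\mathbb T}C[X^+].
\]
This $C[X^+]$-module is finitely generated by Proposition \ref{P: finite}. It is not torsion, because $\operatorname{Eis}$ defines a non-zero map from it to a torsion-free module. By Nakayama's lemma, its fibre at every point of $\bS(C)$ is non-zero. A non-zero linear form on the fibre at $\epsilon$ is an eigenform with
\[
 s_x(\mu)=\chi(\mu(\varpi_x))\,\epsilon(\mu)^{\deg(x)}=\varrho(\Frob_x)(\mu)\qquad(x\notin S).\qedhere
\]
\end{proof}

\end{document}
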